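\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Pa}{\mathcal P}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\overline\partial}
\newcommand{\db}{\overline\partial_b}
\newcommand{\dbs}{\overline\partial_b^{*}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[The Kohn Laplacian and the CR positive mass theorem]{The Kohn Laplacian and the positive mass theorem on asymptotically flat CR manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

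\begin{abstract}
Let $(X,T^{1,0}X,\theta)$ be a strongly pseudoconvex pseudohermitian manifold of dimension $2n+1$ that is asymptotic to the Heisenberg group, and let $\rho$ be the Heisenberg norm on its end. If $n=1$, assume, as Hsiao and Yung do, that $X$ is a blow-up of a compact embeddable CR manifold. If $n\geq2$, nothing more is assumed.

We solve $\dbs\db u=F$ on $(0,n-1)$ forms, with $u=O(\rho^{-\mu})$ for all compatible data $F=O(\rho^{-\mu-2})$, whenever $-1<\mu<2n+1$. The result fails at both endpoints. In dimension 3 it removes the loss of decay in the theorem of Hsiao and Yung. As an application, we prove the CR positive mass theorem, including rigidity, in every dimension $2n+1\geq5$, with no spin or sphericity assumption. This settles the remaining case of the CR Yamabe minimizer problem in these dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

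\subsection{Motivation from CR geometry}\label{s:motivation}

The positive mass theorem of Cheng, Malchiodi and Yang \cite{CMY} in 3-dimensional CR geometry depends on solving a Kohn Laplacian on a non-compact manifold. We first recall the setting.

Let $\hat X$ be a compact connected strongly pseudoconvex CR 3-manifold and let $p\in\hat X$. Take a contact form $\hat\theta$ that admits CR normal coordinates at $p$, and let $\hat\rho$ be the Heisenberg norm in these coordinates. Put $X=\hat X\setminus\{p\}$. Let $\E(\hat\rho^k)$ be the space of smooth functions on $X$ whose horizontal derivatives of order $j$ are $O(\hat\rho^{k-j})$ for all $j\geq0$. Suppose that $G_p\in C^\infty(X)$ is positive and that
\[
G_p-\tfrac1{2\pi}\hat\rho^{-2}-A\in\E(\hat\rho^1)
\]
for a constant $A$. We call $X$, with the contact form $\theta=G_p^2\hat\theta$, a \emph{blow-up} of $\hat X$. It is an \emph{embeddable blow-up} if $\hat X$ is CR embeddable in some $\C^N$.

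In \cite{CMY} one finds a function $\tilde\beta\in\E(\hat\rho^{-1})$ with $\Box_b\tilde\beta\in\E(\hat\rho^4)$, which has to be corrected to a function in the kernel of $\Box_b$. Hsiao and Yung \cite[Theorem 1.1]{HY} supplied the correction. They proved that on an embeddable blow-up
\begin{equation}\label{e:HY}
\Box_bu=\Box_b\tilde\beta\quad\text{has a solution}\quad u\in\bigcap_{0<\delta<1}\E(\hat\rho^{1+\delta}),
\end{equation}
and they later gave a second approach through $L^p$ spaces \cite{HY2}. A Bochner formula in the spirit of Witten \cite{Wi} then expresses the mass in terms of non-negative quantities and the CR Paneitz operator. Takeuchi \cite{Ta} showed that this operator is non-negative whenever $\hat X$ is embeddable.

Two questions remain. First, $\Box_b$ maps $\E(\hat\rho^k)$ to $\E(\hat\rho^{k+2})$, so the natural conclusion in \eqref{e:HY} is $u\in\E(\hat\rho^2)$. This is just outside the range of the mapping theorem in \cite{HY}. Second, one would like to have the whole theory in higher dimensions. There, positivity of the mass is known for blow-ups of closed \emph{spherical} manifolds. Cheng, Chiu and Yang \cite{CCY} proved it in dimensions at least 7, and in dimension 5 under a condition on the Green's function of the universal cover. Cheng and Chiu \cite{CC} proved it for spherical spin 5-manifolds. See Cheng's survey \cite{Ch}. Afeltra, Ho and Pinamonti \cite[Section 1]{AHP} record as open the conjecture that in dimensions greater than 3 no additional hypothesis is needed. This paper answers both questions.

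\subsection{The main results}

On the Heisenberg group $\Hn=\C^n\times\R$, put
\[
\theta_0=dt+\frac i2\sum_j(z_jd\bar z_j-\bar z_jdz_j),\qquad
Z^0_j=\frac{\partial}{\partial z_j}+\frac i2\bar z_j\frac{\partial}{\partial t}.
\]
The functions $z_j$ and $w=t+\frac i2|z|^2$ are CR. Let $\rho=|w|^{1/2}$ and $\delta_r(z,t)=(rz,r^2t)$. A function or differential form $\gamma$, defined for large $\rho$, has \emph{weight} $a$ if $r^{-a}\delta_r^*\gamma$ stays bounded in $C^\infty(\{1\leq\rho\leq2\})$ as $r\to\infty$.

Let $(X,T^{1,0}X,\theta)$ be a connected strongly pseudoconvex pseudohermitian manifold of dimension $2n+1$, without boundary. It is \emph{asymptotically flat of order $\tau>0$} if it is the union of a compact set and an end $\{\rho\geq r_0\}\subset\Hn$, on which there is an admissible coframe $\theta^1,\dots,\theta^n$ with $d\theta=i\sum\theta^j\wedge\theta^{\bar j}$ such that
\begin{equation}\label{e:AF}
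\theta-\theta_0\text{ has weight }2-\tau,\qquad\theta^j-dz_j\text{ has weight }1-\tau.
\end{equation}
The CR structure need not extend to any compactification of $X$.

Let $\E^a$ be the space of smooth $(0,q)$ forms on $X$ whose coefficients in this coframe have weight $a$. A form is \emph{tempered} if it belongs to some $\E^a$. After an inversion of coordinates, a 3-dimensional blow-up is asymptotically flat of order 2 (see \cite[Section 2]{CMY}), and
\[
\E(\hat\rho^k)=\E^{-k}.
\]
We write $\Box_b=\dbs\db+\db\dbs$ and $\Box_b'=\dbs\db$, where $\dbs$ is the formal adjoint. On functions the two operators agree.

\begin{thm}\label{t:main}
Let $X$ be asymptotically flat, of dimension $2n+1$ and of any order $\tau>0$. If $n=1$, assume that $X$ is an embeddable blow-up. Let
\[
-1<\mu<2n+1.
\]
Suppose that $F\in\E^{-\mu-2}$ and that $F=\dbs\alpha$ for some tempered $(0,n)$ form $\alpha$. Then there is a $(0,n-1)$ form $u\in\E^{-\mu}$ with
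\[
\Box_b'u=F.
\]
All such solutions have the same $\db u$.
\end{thm}

The conditions on $F$ are plainly necessary. In Appendix 2 we show that existence fails at $\mu=-1$ and at $\mu=2n+1$, even on $\Hn$, and that embeddability cannot be dropped when $n=1$.

\begin{cor}\label{c:beta}
\begin{enumerate}[(a)]
\item The equation in \eqref{e:HY} has a solution $u\in\E(\hat\rho^2)$.
\item Let $X$ be as in Theorem~\ref{t:main}, with $0<\tau<2n+2$. Let $\beta_0$ be a smooth $(0,n-1)$ form equal to $\bar z_1\theta^{\bar2}\wedge\dots\wedge\theta^{\bar n}$ near infinity. Then there is a form $\beta$ with $\beta-\beta_0\in\E^{1-\tau}$ and $\Box_b'\beta=0$.
\end{enumerate}
\end{cor}

These are the cases $F=\Box_b\tilde\beta$, $\mu=2$ and $F=\Box_b'\beta_0$, $\mu=\tau-1$ of the theorem.

We turn to the mass. Let $\omega=\sum_j\omega_j^j$ be the trace of the Tanaka--Webster connection forms, and let $R$ be the scalar curvature. Put $dV=\theta\wedge d\theta^n$ and
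\[
\Theta=\theta^1\wedge\dots\wedge\theta^n,\qquad dz=dz_1\wedge\dots\wedge dz_n,\qquad b_n=n!\,i^{n^2},
\]
so that $d\theta^n=b_n\Theta\wedge\ol\Theta$. Orient $X$ by $dV$, and $\{\rho=r\}$ as the boundary of the region it encloses. Define
\begin{equation}\label{e:mass}
m(\theta)=\lim_{r\to\infty}\re\int_{\{\rho=r\}}\M,\qquad
\M=ni\bigl(\omega\wedge\theta\wedge d\theta^{n-1}+b_n\,dz\wedge\ol\Theta\bigr).
\end{equation}
The first term of $\M$ is the integrand of the $p$-mass of \cite{CMY,CC}. The second term makes the limit exist as soon as $\tau>n$ and $R\in L^1$, which is the counterpart of Bartnik's condition \cite{Ba} for the ADM mass. For ends that are conformally flat to leading order $\rho^{-2n}$, as in \cite{CMY,CC}, $m(\theta)$ is $\frac{2n+2}{n+2}$ times the $p$-mass; see Appendix 1.

\begin{thm}\label{t:pmt}
Let $X$ be asymptotically flat, of dimension $2n+1\geq5$ and of order $\tau>n$. Suppose that $R\geq0$ and $R\in L^1(dV)$. Then $m(\theta)\geq0$. If $m(\theta)=0$, then $X$ is isomorphic to $(\Hn,\theta_0)$ as a pseudohermitian manifold.
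\end{thm}

\begin{cor}\label{c:yamabe}
Let $\hat X$ be a closed connected strongly pseudoconvex CR manifold of dimension at least $5$ that is not CR equivalent to the sphere. Then its CR Yamabe constant is strictly smaller than that of the sphere, and is attained.
\end{cor}

The new case of Corollary~\ref{c:yamabe} is that of general spherical 5-manifolds. The other cases are due to \cite{JL2,CCY,CC}. We do not treat manifolds with more than one end, nor 3-dimensional ends other than blow-ups.

\subsection{Strategy}

The results rest on three theorems. The first provides CR functions with prescribed growth. Let $\chi$ be a cut-off function, $0\leq\chi\leq1$, supported in the interior of the end and equal to 1 near infinity.

\begin{thm}\label{t:CR}
Let $X$ be asymptotically flat of order $\tau>0$, with $n\geq2$. Put $\tau_1=\min(\tau,1)$. There are smooth CR functions $\zeta_1,\dots,\zeta_n,\Psi$ on $X$ such that
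\[
\zeta_j-\chi z_j\in\E^{1-\tau},\qquad\Psi+i\chi w\in\E^{2-\tau_1},
\]
and such that $\Psi\neq0$ and $|\arg\Psi|\leq2\pi/3$ everywhere.
\end{thm}

The second covers the middle range of weights, where the full Kohn Laplacian can be solved as well.

\begin{thm}\label{t:middle}
Let $X$ and $F$ be as in Theorem~\ref{t:main}, with $0<\mu<2n$. Then there is $u\in\E^{-\mu}$ with $\Box_bu=\Box_b'u=F$.
\end{thm}

The third controls the derivative along the Reeb field $T$, which is the term without a sign in the CR Bochner formula. For a $(0,n-1)$ form $u$, put
\[
\Pa(u)=\norm{\Box_b'u}^2-\re\,(i\nabla_T\db u\,|\,\db u).
\]
When $n=1$, this is a multiple of the quadratic form of the CR Paneitz operator.

\begin{thm}\label{t:P}
Let $X$ be asymptotically flat, with $n\geq2$. Then $\Pa(u)\geq0$ for every $(0,n-1)$ form $u\in\E^{-\mu}$ with $\mu>n-1$.
\end{thm}

\subsection{Outline of proofs}

For $1\leq q\leq n-1$, the operator $\Box_b$ on $(0,q)$ forms can be solved in weighted spaces, up to an obstruction. The argument follows the pattern familiar from \cite{Ba}; see \cite{Chiu} for weighted Folland--Stein spaces. The obstruction is removed by multiplying with CR functions that decay fast and tend to 1. The same functions shift weights, since they commute with $\db$. Both uses of a CR function come from \cite[Sections 5 and 9]{HY}.

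Arbitrary real powers of $\Psi$ then allow us to solve the first order equations for $\db$ and $\dbs$ in top degree at \emph{every} weight. The only restriction left on $\mu$ comes from the Szeg\H{o} projection of $\Hn$. This is why the range in Theorem~\ref{t:main} is longer, by one at each end, than that in Theorem~\ref{t:middle}.

For Theorem~\ref{t:P} we close up the end by means of $\zeta$ and $\Psi$, fill the resulting manifold with a K\"ahler manifold, and apply the Hodge--Riemann relations. The idea of getting the sign from primitive forms on a filling is Takeuchi's \cite{Ta}, who treats functions when $n=1$ using an asymptotically complex hyperbolic metric. We use a metric that is smooth up to the boundary. This produces an extra boundary term, which measures the distance to Rumin's lift \cite{Ru} and has the favourable sign.

The proof of Theorem~\ref{t:pmt} follows the plan of \cite{CMY}, with $(0,n-1)$ forms in place of functions. On $(0,n)$ forms the Bochner formula contains only the scalar curvature; compare the role of the canonical bundle in the K\"ahler mass formula of Hein and LeBrun \cite{HeLe}. We obtain
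\begin{equation}\label{e:identity}
m(\theta)=\int_X\bigl(|\nabla_b\db\beta|^2+R|\db\beta|^2\bigr)dV+n\Pa(u),
\end{equation}
where $\Box_b'\beta=0$ and $u$ is the decaying part of $\beta$. If the mass vanishes, we apply Theorem~\ref{t:P} to nearby hypersurfaces in the filling and conclude that the torsion vanishes.

\subsection{Definitions and notations}

An admissible coframe annihilates $T$ and $T^{0,1}X$, and is always normalized by $d\theta=i\sum\theta^j\wedge\theta^{\bar j}$. The dual frame is $Z_1,\dots,Z_n$. The Tanaka--Webster connection $\nabla$ has skew-Hermitian connection forms, and
\[
d\theta^j=\sum_k\bigl(\theta^k\wedge\omega_k^j+A^j_{\bar k}\,\theta\wedge\theta^{\bar k}\bigr),\qquad
d\omega\equiv\sum_{j,k}R_{j\bar k}\theta^j\wedge\theta^{\bar k}\pmod\theta .
\]
Here $A^j_{\bar k}$ is the torsion and $R=\sum R_{j\bar j}$. We put $|\nabla_bu|^2=\sum(|\nabla_{Z_j}u|^2+|\nabla_{Z_{\bar j}}u|^2)$.

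A $(0,q)$ form is a combination of the products $\theta^{\bar J}$, $|J|=q$. These are declared orthonormal, and $(\cdot\,|\,\cdot)$ is the inner product of $L^2(dV)$. Our normalizations differ from those of \cite{HY} only by constants. The \emph{$(0,q)$ part} of a $q$-form $v$ is the $(0,q)$ form with the same restriction to $T^{0,1}X$. Applying $\db$ to it gives the $(0,q+1)$ part of $dv$. If $\iota_{\bar j}$ denotes contraction with $Z_{\bar j}$, then
\[
\db=\sum_j\theta^{\bar j}\wedge\nabla_{Z_{\bar j}},\qquad\dbs=-\sum_j\iota_{\bar j}\nabla_{Z_j}.
\]
Thus $\db$ commutes with multiplication by CR functions, and $\dbs$ with multiplication by their conjugates. A form in the kernel of $\dbs$ is called \emph{coclosed}.

Let $Q=2n+2$. Extend $\rho$ to a positive smooth function on $X$. Put $\eta_r=\eta(\rho/r)$, where $\eta$ is smooth, $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. The spaces $\E^a$ carry their natural Fr\'echet topologies. A family that is bounded in $\E^a$ and converges in $C^\infty$ on compact sets converges in $\E^{a'}$ for every $a'>a$. This applies to $\eta_ru\to u$ when $u\in\E^a$. Inserting $\eta_r$ also shows that
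\begin{equation}\label{e:parts}
(\db u\,|\,v)=(u\,|\,\dbs v)\qquad\text{if }u\in\E^a,\ v\in\E^b,\ a+b<-2n-1.
\end{equation}

The operators on $\Hn$ are written $\dbar_0$, $\dbar_0^*$, $\Box_0$, $\Box_0'$. We identify $(0,q)$ forms supported in the end with $(0,q)$ forms on $\Hn$ by matching $\theta^{\bar J}$ with $d\bar z_J$. By \eqref{e:AF}, the rescaled coframes $(r^{-2}\delta_r^*\theta,r^{-1}\delta_r^*\theta^j)$ converge to the flat one in $C^\infty$ on every annulus, at the rate $r^{-\tau}$. Hence $\db$ and $\dbs$ map $\E^a$ to $\E^{a-1}$, the form $\omega$ has weight $-\tau$, and the curvature is $O(\rho^{-2-\tau})$. Moreover, for $u\in\E^a$ supported in the end,
\begin{equation}\label{e:compare}
(\db-\dbar_0)u,\ (\dbs-\dbar_0^*)u\in\E^{a-1-\tau},\qquad(\Box_b-\Box_0)u\in\E^{a-2-\tau}.
\end{equation}
Weights are preserved by $d$ and add under wedge products. A $(2n+1)$-form of negative weight is integrable. The integral over $\{\rho=r\}$ of a $2n$-form of negative weight tends to zero.

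Sections~\ref{s:flat} and \ref{s:key} contain the weighted theory of $\Box_b$, and Section~\ref{s:CR} proves Theorem~\ref{t:CR}. Theorems~\ref{t:middle}, \ref{t:main}, \ref{t:P} and \ref{t:pmt} are proved, in this order, in Sections~\ref{s:middle} to \ref{s:pmt}. Appendix 1 derives Corollary~\ref{c:yamabe}, and Appendix 2 gives the counterexamples.

\section{Some properties of the flat Kohn Laplacian}\label{s:flat}

We use two classical facts about $\Hn$. If $1\leq q\leq n-1$, there is an operator $N_0$ with $\Box_0N_0=N_0\Box_0=I$ on compactly supported smooth $(0,q)$ forms. It acts on each coefficient by convolution with a kernel that is homogeneous of degree $2-Q$ and smooth away from the origin \cite[Sections 5--7]{FS}.

Next, a $(0,n)$ form $f\,d\bar z$ is coclosed exactly when $\bar f$ is CR. So the orthogonal projection $S$ onto the coclosed $(0,n)$ forms in $L^2$ is the conjugate of the Szeg\H{o} projection. It is convolution with a distribution that is homogeneous of degree $-Q$ and smooth away from the origin \cite[Chapters XII--XIII]{St}.

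The following lemma is the analogue at infinity of \cite[Theorem 2.4]{HY}.

\begin{lem}\label{l:kernel}
On $\Hn$, these convolutions define continuous maps
\[
N_0\colon\E^{-\mu-2}\to\E^{-\mu}\quad(0<\mu<2n),\qquad S\colon\E^{-\nu}\to\E^{-\nu}\quad(0<\nu<Q).
\]
For $0<\mu<2n$ we have $\Box_0N_0=I$ on $\E^{-\mu-2}$ and $N_0\Box_0=I$ on $\E^{-\mu}$.
\end{lem}

\begin{proof}
Let $k$ be either kernel, of degree $j-Q$, and let $f\in\E^{-\nu}$ with $j<\nu<Q$. For $r\geq1$ put $f_r=r^\nu f\circ\delta_r$, so that $r^{\nu-j}(f*k)\circ\delta_r=f_r*k$. We must bound this in $C^\infty(\{1\leq\rho\leq2\})$.

Let $\phi$ be a test function on $\Hn\setminus\{0\}$ that equals 1 on $\{\frac12\leq\rho\leq4\}$. The functions $\phi f_r$ are bounded in $C_0^\infty$, so the functions $(\phi f_r)*k$ are bounded in $C^\infty$. For $(1-\phi)f_r$ we differentiate under the integral sign. Since $|f_r|\leq C\rho^{-\nu}$, with $\rho$ the homogeneous norm, each derivative is bounded by a multiple of $\int\rho^{-\nu}(1+\rho)^{j-Q}dV$, which is finite. This proves continuity. The last assertion follows by approximating $f$ with $\eta_rf$.
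\end{proof}

\section{A key mapping property}\label{s:key}

In this section $n\geq2$ and $1\leq q\leq n-1$. Lowering $\tau$ if necessary, we assume $\tau\leq1$. Let $\K^q$ be the space of $(0,q)$ forms $h$ with $\Box_bh=0$ that lie in $\E^{-\mu}$ for some $\mu>0$.

\begin{prop}\label{p:key}
\begin{enumerate}[(a)]
\item Every $h\in\K^q$ lies in $\E^{-\mu}$ for all $\mu<2n$, and satisfies $\db h=0$ and $\dbs h=0$.
\item Let $0<\mu<2n$. If $F\in\E^{-\mu-2}$ and $(F\,|\,h)=0$ for all $h\in\K^q$, then $F=\Box_bu$ for some $u\in\E^{-\mu}$.
\end{enumerate}
\end{prop}

The integrals in (b) converge by (a). The proof needs two lemmas.

\begin{lem}\label{l:decay}
\begin{enumerate}[(a)]
\item If $\rho^{-1}u\in L^2$ and $\Box_bu\in\E^{-n-2}$, then $u\in\E^{-n}$.
\item If $0<\mu'<\mu<2n$, $u\in\E^{-\mu'}$ and $\Box_bu\in\E^{-\mu-2}$, then $u\in\E^{-\mu}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In these degrees $\Box_b$ is hypoelliptic. Kohn's interior estimates \cite[Chapter 5]{FK} bound each $C^k$ norm of a form on a compact set by its $L^2$ norm and a $C^{k'}$ norm of its Kohn Laplacian on a neighbourhood. The constants are uniform for strongly pseudoconvex structures that converge in $C^\infty$.

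Apply this to the rescaled structures on $\{\frac12<\rho<4\}$ and to the forms with coefficients $r^nu\circ\delta_r$. These are bounded in $L^2$, because $2n-Q=-2$. Their Kohn Laplacians have coefficients $r^{n+2}(\Box_bu)\circ\delta_r$, which are bounded in $C^\infty$.

(b) By \eqref{e:compare}, $\Box_0(\chi u)\in\E^{-\mu''-2}$ with $\mu''=\min(\mu,\mu'+\tau)$. By Lemma~\ref{l:kernel}, $\chi u=N_0\Box_0(\chi u)\in\E^{-\mu''}$. Repeat this finitely many times.
\end{proof}

Put $D(u,v)=(\db u\,|\,\db v)+(\dbs u\,|\,\dbs v)$.

\begin{lem}\label{l:coercive}
There are a compact set $K\subset X$ and a constant $C$ such that, for all compactly supported smooth $(0,q)$ forms $u$,
\[
\norm{\nabla_bu}^2+\norm{\rho^{-1}u}^2\leq C\bigl(D(u,u)+\norm{u}_{L^2(K)}^2\bigr).
\]
\end{lem}

\begin{proof}
Tanaka's Weitzenb\"ock formula \cite{Tan} states that, up to a curvature term of order zero,
\[
\Box_b=\frac qn\sum_j\nabla_{Z_j}^*\nabla_{Z_j}+\frac{n-q}n\sum_j\nabla_{Z_{\bar j}}^*\nabla_{Z_{\bar j}}.
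\]
Hence $D(u,u)\geq\frac1n\norm{\nabla_bu}^2-C\int\rho^{-2-\tau}|u|^2dV$.

Consider the real horizontal vector field $V=\chi\rho^{-2}\sum(z_jZ_j+\bar z_jZ_{\bar j})$, whose length is $O(\rho^{-1})$. On $\Hn$ we have $0\leq\sum(z_jZ^0_j+\bar z_jZ^0_{\bar j})\rho\leq\rho$, so near infinity the flat divergence is at least $(2n-2)\rho^{-2}$. Therefore $\operatorname{div}V\geq\rho^{-2}$ outside a compact subset of $X$. From $\int|u|^2\operatorname{div}V\,dV=-\int V(|u|^2)\,dV$ and the Cauchy--Schwarz inequality we get
\[
\norm{\rho^{-1}u}^2\leq C\bigl(\norm{\nabla_bu}^2+\norm{u}_{L^2(K)}^2\bigr).
\]
After enlarging $K$, this absorbs the part of the curvature term outside $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
The decay in (a) follows from Lemma~\ref{l:decay}(b). Then \eqref{e:parts} gives $D(h,h)=0$.

For (b), suppose first that $\mu\leq n$, and put $v=\chi N_0(\chi F)\in\E^{-\mu}$. Then $F-\Box_bv\in\E^{-\mu-\tau-2}$ by \eqref{e:compare}. It is still orthogonal to $\K^q$, by (a) and \eqref{e:parts}. Finitely many such steps reduce the problem to the case $n<\mu<2n$, in which $\rho F\in L^2$.

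Let $\mathcal H$ be the completion of the test forms in the norm on the left side of Lemma~\ref{l:coercive}. The restriction $\mathcal H\to L^2(K)$ is compact, by the subelliptic estimate for $\nabla_b$. So the Fredholm alternative applies: there is $u\in\mathcal H$ with $D(u,v)=(F\,|\,v)$ for all $v\in\mathcal H$, provided that $F$ is orthogonal to the null space of $D$. By Lemma~\ref{l:decay}(a), this null space is contained in $\K^q$. Thus $u$ exists, and the two parts of Lemma~\ref{l:decay} show that $u\in\E^{-\mu}$.
\end{proof}

\section{Construction of the CR functions}\label{s:CR}

\begin{lem}\label{l:correct}
Let $n\geq2$ and $0<\mu<2n$. Let $g$ be a smooth function such that $\db g$ lies in $\E^{-\mu-2}$ and is orthogonal to $\K^1$. Then $g+\E^{-\mu-1}$ contains a CR function.
\end{lem}

\begin{proof}
Solve $\Box_bv=\db g$ with $v\in\E^{-\mu}$. The form
\[
h=\db(g-\dbs v)=\dbs\db v
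\]
is annihilated by $\db$ and by $\dbs$, so $h\in\K^1$. By Proposition~\ref{p:key}(a) and \eqref{e:parts},
\[
\norm h^2=(\db g\,|\,h)-(\dbs v\,|\,\dbs h)=0.
\]
Hence $g-\dbs v$ is CR.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:CR}]
Start with $g=(1-i\chi w)^{-1}\in\E^{-2}$. Then $\db g\in\E^{-3-\tau_1}$, and $\db g$ is orthogonal to $\K^1$ by \eqref{e:parts}. Since $1+\tau_1<2n$, Lemma~\ref{l:correct} gives a CR function $\psi\in g+\E^{-2-\tau_1}$. Near infinity, $\Psi_0=1/\psi$ is a CR function, and $\Psi_0+iw$ has weight $2-\tau_1$. Choose a cut-off $\chi_1$, equal to 1 near infinity, on whose support $|\Psi_0+iw|\leq|w|/2$. Since $\re(-iw)\geq0$, we have $|\arg\Psi_0|\leq2\pi/3$ there. Note that
\begin{equation}\label{e:sector}
|1+\lambda|\geq\tfrac12(1+|\lambda|)\qquad\text{if }|\arg\lambda|\leq2\pi/3.
\end{equation}

We claim that the orthogonality condition in Lemma~\ref{l:correct} holds automatically when $g$ is tempered. Put $\phi_\varepsilon=1-\chi_1+\chi_1(1+\varepsilon\Psi_0)^{-k}\in\E^{-2k}$. For large $k$ and $h\in\K^1$, \eqref{e:parts} gives
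\[
0=(\db(\phi_\varepsilon g)\,|\,h)=(\phi_\varepsilon\db g\,|\,h)+(g\,\db\phi_\varepsilon\,|\,h).
\]
As $\varepsilon\to0$, the functions $\phi_\varepsilon$ tend to 1 boundedly. The forms $\db\phi_\varepsilon$ are supported in the compact set $\operatorname{supp}d\chi_1$ and tend to 0 uniformly. So $(\db g\,|\,h)=0$, as claimed.

Now apply the lemma to $g=\chi_1\Psi_0$, for which $\db g$ has compact support. We get a CR function on $X$ in $-i\chi w+\E^{2-\tau_1}$. Outside a compact set, its values lie in the sector $\{\lambda\neq0:|\arg\lambda|\leq2\pi/3\}$. This sector is preserved by adding positive numbers, so adding a large constant gives $\Psi$.

Finally, $\db(\chi z_j)\in\E^{-\tau}$. Choose $s$ with $2s-\tau=-3$. The lemma with $\mu=1$ gives a CR function in $\Psi^s\chi z_j+\E^{-2}$. Multiplying it by $\Psi^{-s}$ gives $\zeta_j$.
\end{proof}

On an embeddable blow-up of dimension 3, \cite[Theorem 4.4]{HY} provides a CR function $\psi\in C^\infty(\hat X)$ that vanishes only at $p$, with $\re\psi\geq0$ and $|\psi|\simeq\hat\rho^2$. In this case we put $\Psi=1/\psi$.

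So every $X$ as in Theorem~\ref{t:main} carries a CR function $\Psi\in\E^2$ with $|\Psi|\simeq\rho^2$ and $|\arg\Psi|\leq2\pi/3$. The powers $\Psi^s\in\E^{2s}$, $s\in\R$, are CR. So are the functions
\[
M_\varepsilon=(1+\varepsilon\Psi)^{-k}\in\E^{-2k},\qquad0<\varepsilon<1,
\]
where $k$ will always be taken as large as needed. By \eqref{e:sector}, they are bounded in $\E^0$. They tend to 1 in $C^\infty$ on compact sets as $\varepsilon\to0$.

\section{Proof of Theorem~\ref{t:middle}}\label{s:middle}

Suppose first that $n\geq2$. For $h\in\K^{n-1}$ we have
\[
(F\,|\,h)=\lim_{\varepsilon\to0}(\dbs\alpha\,|\,M_\varepsilon h)=\lim_{\varepsilon\to0}(\alpha\,|\,M_\varepsilon\db h)=0.
\]
So Proposition~\ref{p:key} gives $u\in\E^{-\mu}$ with $\Box_bu=F$. The form
\[
h'=\db\dbs u=\dbs(\alpha-\db u)
\]
is annihilated by $\db$ and $\dbs$, so it belongs to $\K^{n-1}$. By \eqref{e:parts}, $\norm{h'}^2=(\dbs u\,|\,\dbs h')=0$. Hence $\Box_b'u=F$.

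For $n=1$ we quote \cite[Theorems 1.3 and 1.4]{HY}. Let $\Pi$ be the orthogonal projection of $L^2(G_p^{-2}dV)$ onto the CR functions in that space. The operator $G_p^2\Box_b$ has closed range there; let $N$ be its partial inverse. For $0<\mu<2$ these operators extend, by formulas that do not depend on $\mu$, to continuous maps
\[
\Pi\colon\E^{2-\mu}\to\E^{2-\mu},\qquad N\colon\E^{2-\mu}\to\E^{-\mu},\qquad\text{with}\quad G_p^2\Box_bN+\Pi=I.
\]
If $\alpha'$ is a test form, then $G_p^2\dbs\alpha'$ is orthogonal to the CR functions in $L^2(G_p^{-2}dV)$, so $\Pi(G_p^2\dbs\alpha')=0$. Take $\alpha'=\eta_r\ol M_\varepsilon\alpha$ and let $r\to\infty$. This gives $\Pi(G_p^2\ol M_\varepsilon F)=0$. Letting $\varepsilon\to0$ gives $\Pi(G_p^2F)=0$. Both limits are taken in $\E^{2-\mu'}$ with $0<\mu'<\mu$. Thus $u=N(G_p^2F)$ is the required solution. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

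We may again assume $\tau\leq1$. We first solve the first order equations at all weights.

\begin{lem}\label{l:first}
Let $X$ be as in Theorem~\ref{t:main}, and let $a\in\R$.
\begin{enumerate}[(a)]
\item If $\alpha$ is a tempered $(0,n)$ form and $\dbs\alpha\in\E^a$, then $\dbs\alpha=\dbs\alpha'$ for some $\alpha'\in\E^{a+1}$.
\item Let $\alpha\in\E^a$ be a $(0,n)$ form that is orthogonal to all coclosed forms in $\E^{-b}$, for some $b>a+Q$. Then $\alpha=\db v$ for some $v\in\E^{a+1}$.
\end{enumerate}
By \eqref{e:parts}, part (b) applies whenever $\alpha\in\E^a$ is $\db$ of a tempered form.
\end{lem}

\begin{proof}
(a) Choose $s$ with $a+2s=-3$. Theorem~\ref{t:middle} gives $u\in\E^{-1}$ with $\Box_b'u=\dbs(\ol\Psi^s\alpha)$. Take $\alpha'=\ol\Psi^{-s}\db u$.

(b) Choose $s$ with $a+2s=-n-\frac32$. Theorem~\ref{t:middle} with $\mu=n+\frac12$ gives $u\in\E^{-n-1/2}$ such that $h=\Psi^s\alpha-\db u$ is coclosed. We have $h\in L^2$ and
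\[
(h\,|\,\ol M_\varepsilon h)=(\alpha\,|\,\ol\Psi^s\ol M_\varepsilon h)-(u\,|\,\dbs(\ol M_\varepsilon h))=0.
\]
Letting $\varepsilon\to0$ gives $h=0$. Take $v=\Psi^{-s}u$.
\end{proof}

The lemma applies in particular to $\Hn$, since $\mathbb H^1$ is a blow-up of the standard sphere.

\begin{lem}\label{l:szego}
Let $0<\nu<Q$, and let $\alpha\in\E^{-\nu}$ be a $(0,n)$ form on $\Hn$.
\begin{enumerate}[(a)]
\item $S\alpha$ is coclosed, and $\alpha-S\alpha=\dbar_0v$ for some $v\in\E^{1-\nu}$.
\item If $\alpha$ is coclosed, then $S\alpha=\alpha$. If $\alpha=\dbar_0v$ with $v\in\E^{1-\nu}$, then $S\alpha=0$.
\end{enumerate}
\end{lem}

\begin{proof}
All limits are taken in $\E^{-\nu'}$ with $0<\nu'<\nu$, where $S$ is continuous. The form $S(\eta_r\alpha)$ is coclosed, and $\eta_r\alpha-S(\eta_r\alpha)$ is orthogonal to all coclosed forms in $\E^{-Q}\subset L^2$. Both properties pass to the limit, and Lemma~\ref{l:first}(b) gives (a). For (b), pass to the limit in the $L^2$ identities $S(\ol M_\varepsilon\alpha)=\ol M_\varepsilon\alpha$ and $S\dbar_0(\eta_rv)=0$.
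\end{proof}

\begin{lem}\label{l:improve}
Let $0<\nu'<\nu<Q$. Suppose that $\alpha\in\E^{-\nu}$ is a $(0,n)$ form on $X$, that $u\in\E^{1-\nu'}$, and that $\Box_b'u=\dbs\alpha$. Then $\db u=\db u'$ for some $u'\in\E^{1-\nu}$.
\end{lem}

\begin{proof}
By iteration, it is enough to treat $\nu\leq\nu'+\tau$. Put $h=\alpha-\db u\in\E^{-\nu'}$. Since $\dbs h=0$, \eqref{e:compare} gives $\dbar_0^*(\chi h)\in\E^{-\nu-1}$. By Lemma~\ref{l:first}(a) on $\Hn$,
\[
\chi h=h_0+e_1,\qquad\dbar_0^*h_0=0,\quad e_1\in\E^{-\nu}.
\]
By \eqref{e:compare} again, we also have
\[
\chi h=-\dbar_0(\chi u)+e_2,\qquad e_2\in\E^{-\nu}.
\]
Apply $S$ to both expressions. Lemma~\ref{l:szego}(b) gives $h_0=S(e_2-e_1)\in\E^{-\nu}$. Hence $\db u\in\E^{-\nu}$, and Lemma~\ref{l:first}(b) on $X$ provides $u'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $\nu=\mu+1\in(0,Q)$. By Lemma~\ref{l:first}(a), we may take $\alpha\in\E^{-\nu}$. The case $0<\mu<2n$ is Theorem~\ref{t:middle}.

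If $2n\leq\mu<2n+1$, Theorem~\ref{t:middle} gives a solution in $\E^{-1}$. Lemma~\ref{l:improve} replaces it by a solution in $\E^{-\mu}$.

If $-1<\mu\leq0$, use Lemma~\ref{l:szego}(a) to write $\chi\alpha=S(\chi\alpha)+\dbar_0v$ with $v\in\E^{-\mu}$. By \eqref{e:compare},
\[
F-\Box_b'(\chi v)=\dbs\bigl(\alpha-\db(\chi v)\bigr)\in\E^{-\mu-\tau-2}.
\]
This reduces the problem for $\mu$ to the problem for $\mu+\tau$. After finitely many steps the exponent lies in $(0,1]$, where Theorem~\ref{t:middle} applies.

For uniqueness, let $u\in\E^{-\mu}$ and $\Box_b'u=0$. By Lemma~\ref{l:improve} with $\alpha=0$, we have $\db u=\db u'$ with $u'\in\E^{-n-1/2}$. Then \eqref{e:parts} gives $\norm{\db u'}^2=(u'\,|\,\Box_b'u')=0$.
\end{proof}

\section{Proof of Theorem~\ref{t:P}}\label{s:P}

\subsection{An integral identity}

Let $\alpha$ be a $(0,n)$ form on a strongly pseudoconvex pseudohermitian manifold, and write $\alpha=f\ol\Theta$ locally. Since $\nabla\ol\Theta=\omega\otimes\ol\Theta$, the covariant derivative of $\alpha$ is given by
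\[
\nabla f:=df+f\omega=\sum_j(f_j\theta^j+f_{\bar j}\theta^{\bar j})+f_0\theta .
\]
In particular $|\dbs\alpha|^2=\sum|f_j|^2$. The structure equations give
\begin{equation}\label{e:dalpha}
d\alpha=\sum_jf_j\theta^j\wedge\ol\Theta+\theta\wedge(f_0\ol\Theta+f\kappa),\qquad
\kappa=\sum_{j,k}\ol{A^j_{\bar k}}\,\theta^k\wedge\iota_{\bar j}\ol\Theta .
\end{equation}
The form $\kappa$ has type $(1,n-1)$, and it vanishes exactly where the torsion does. Put $c_n=(-1)^nib_n=n!\,i^{(n+1)^2}$. Since $\Theta\wedge\kappa=0$,
\begin{equation}\label{e:helicity}
c_n\,\bar\alpha\wedge d\alpha=i\bar ff_0\,dV.
\end{equation}

Now consider an $n$-form $\gamma=\alpha+\theta\wedge\xi$, where $\xi=\sum\xi^j\iota_{\bar j}\ol\Theta$ is a $(0,n-1)$ form. The pull-back of a $(0,n)$ form from a complex manifold to a strongly pseudoconvex hypersurface always has this shape. We have $d\theta\wedge\xi=i\sum\xi^j\theta^j\wedge\ol\Theta$, so the horizontal part of $d\gamma$ is
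\[
d_H\gamma=\sum_j(f_j+i\xi^j)\,\theta^j\wedge\ol\Theta,\qquad|d_H\gamma|^2=\sum_j|f_j+i\xi^j|^2.
\]
Define
\[
I(\gamma)=\re\Bigl(c_n\int\bar\gamma\wedge d\gamma\Bigr).
\]

\begin{lem}\label{l:I}
If $\gamma$ has compact support, then
\[
I(\gamma)=\int\Bigl(|d_H\gamma|^2-\sum_j|f_j|^2+\re(i\bar ff_0)\Bigr)dV.
\]
\end{lem}

\begin{proof}
By Stokes' theorem and $\bar c_n=(-1)^{n+1}c_n$, the pairing $c_n\int\bar\gamma'\wedge d\gamma$ is Hermitian. Hence
\[
I(\gamma)=I(\alpha)+\re\Bigl(c_n\int\theta\wedge\bar\xi\wedge(2\,d\alpha+d\theta\wedge\xi)\Bigr).
\]
From $\bar\xi\wedge\theta^j=(-1)^{n-1}\ol{\xi^j}\,\Theta$ we get $c_n\theta\wedge\bar\xi\wedge\theta^j\wedge\ol\Theta=-i\ol{\xi^j}\,dV$. So the last term is the integral of
\[
\sum_j\bigl(2\re(-i\ol{\xi^j}f_j)+|\xi^j|^2\bigr)=|d_H\gamma|^2-\sum_j|f_j|^2.
\]
Now use \eqref{e:helicity} for $I(\alpha)$.
\end{proof}

When $\gamma=\db u+\theta\wedge\xi$, the lemma reads
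\begin{equation}\label{e:IP}
I(\gamma)=\norm{d_H\gamma}^2-\Pa(u).
\end{equation}
On an asymptotically flat manifold, this remains true for $u\in\E^{-\mu}$ and $\xi\in\E^{-\mu-2}$ with $\mu>n-1$. Indeed, apply the lemma to $\eta_r\gamma$. All integrands are $O(\rho^{-2\mu-4})$ uniformly in $r$, and $2\mu+4>Q$.

\subsection{The compact case}

Let $Y$ be a Hermitian manifold of complex dimension $n+1$. The pointwise Hodge--Riemann relations say that
\begin{equation}\label{e:HR}
c_n\,\ol\Omega\wedge\Omega=-C|\Omega|^2\,d\mathrm{vol}_Y\qquad\text{if $\Omega$ is primitive of type $(1,n)$},
\end{equation}
where $C>0$ depends only on $n$.

\begin{prop}\label{p:compact}
Let $Y$ be a compact K\"ahler manifold of complex dimension $n+1$ with smooth strongly pseudoconvex boundary. Then $\Pa(u)\geq0$ for every smooth $(0,n-1)$ form $u$ on $\partial Y$ and every contact form with positive Levi form.
\end{prop}

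\begin{proof}
Choose a smooth $(0,n-1)$ form $\tilde u$ on $Y$ that agrees with $u$ on $T^{0,1}\partial Y$. Let $\star$ be the conjugate-linear Hodge star, which takes $(0,n)$ forms to $(n+1,1)$ forms. By Kohn's solution of the $\dbar$-Neumann problem \cite[Chapter 3]{FK}, the orthogonal projection onto $\ker\dbar$ in bidegree $(n+1,1)$ preserves smoothness up to the boundary. So we can write
\[
\dbar\tilde u=\alpha_1+\alpha_2,\qquad\dbar(\star\alpha_1)=0,\qquad\star\alpha_2\perp\ker\dbar,
\]
where $\alpha_1$ and $\alpha_2$ are smooth on $Y$.

The last condition implies that $\int_Y\dbar\varphi\wedge\alpha_2=0$ for every smooth $(n+1,0)$ form $\varphi$. Taking $\varphi$ supported in the interior gives $\dbar\alpha_2=0$. Stokes' theorem then gives $\int_{\partial Y}\varphi\wedge\alpha_2=0$ for all $\varphi$. The pull-backs of the forms $\varphi$ are arbitrary multiples of $\theta\wedge\Theta$, so $\alpha_2$ vanishes on $T^{0,1}\partial Y$. Hence $\alpha_1$ pulls back to a form $\gamma=\db u+\theta\wedge\xi$ on $\partial Y$.

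The form $\alpha_1$ is annihilated by $\dbar$ and by its formal adjoint $\vartheta$. Thus $d\alpha_1=\partial\alpha_1$ has type $(1,n)$. Let $\Lambda$ be contraction with the K\"ahler form. Since $\Lambda\alpha_1=0$, the K\"ahler identity gives
\[
\Lambda\partial\alpha_1=[\Lambda,\partial]\alpha_1=i\vartheta\alpha_1=0.
\]
So $d\alpha_1$ is primitive. The boundary orientation of $\partial Y$ is the one given by $\theta\wedge d\theta^n$. By Stokes' theorem and \eqref{e:HR},
\[
I(\gamma)=c_n\int_Yd\bar\alpha_1\wedge d\alpha_1\leq0.
\]
Now \eqref{e:IP} gives $\Pa(u)=\norm{d_H\gamma}^2-I(\gamma)\geq0$.
\end{proof}

\subsection{Closing up the end}

\begin{lem}\label{l:cap}
Let $X$ be asymptotically flat, with $n\geq2$. Every compact subset of $X$ has a neighbourhood that is CR equivalent to an open subset of $\partial Y$, for some $Y$ as in Proposition~\ref{p:compact}.
\end{lem}

\begin{proof}
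Consider the maps $\Phi=(\zeta,i\Psi)$ and $\Phi_0=(z,w)$ from the end to $\C^{n+1}$. The second is the standard embedding of $\Hn$. Put
\[
\Phi_r=\Phi_0+\eta_r(\Phi-\Phi_0).
\]
Let $\delta_r$ act on $\C^{n+1}$ by $(z,w)\mapsto(rz,r^2w)$. By Theorem~\ref{t:CR}, $\delta_r^{-1}\circ\Phi_r\circ\delta_r\to\Phi_0$ in $C^\infty(\{\frac12\leq\rho\leq3\})$. So for large $r$, the map $\Phi_r$ is an immersion on $\{\rho>r/2\}$ and induces a strongly pseudoconvex CR structure there.

Where $\rho<r$, this is the structure of $X$, because $\Phi$ is a CR map. Where $\rho>2r$, it is the structure of $\Hn$. We glue it to the structure of $X$ on $\{\rho<r\}$ and add a point at infinity by the Cayley transform. The result is a closed connected strongly pseudoconvex CR manifold that contains $\{\rho<r\}\subset X$.

Its dimension is at least 5, so it is embeddable by Boutet de Monvel's theorem \cite{BdM}. By Harvey--Lawson \cite{HL} and Lempert \cite[Theorem 8.1]{Le}, a closed embeddable strongly pseudoconvex CR manifold is the boundary of a strongly pseudoconvex domain in a projective manifold. Let $Y$ be the closure of this domain.
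\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:P}]
If $u$ has compact support, transplant it to $\partial Y$ by Lemma~\ref{l:cap}. Choose a contact form on $\partial Y$ that equals $\theta$ near the support of $u$, and apply Proposition~\ref{p:compact}. In general, $\Pa(\eta_ru)\to\Pa(u)$ by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{t:pmt}}\label{s:pmt}

Lowering $\tau$ if necessary, we assume $n<\tau<n+1$.

\subsection{The mass formula}

For a 2-form $\sigma$, define $\operatorname{tr}\sigma$ by
\[
n\,\sigma\wedge\theta\wedge d\theta^{n-1}=(\operatorname{tr}\sigma)\,dV.
\]
Then $\operatorname{tr}(i\theta^j\wedge\theta^{\bar k})=\delta_{jk}$, and the other components of $\sigma$ do not contribute. In particular $\operatorname{tr}(i\,d\omega)=R$. For every 1-form $\lambda$,
\begin{equation}\label{e:div}
d(n\,\lambda\wedge\theta\wedge d\theta^{n-1})=\bigl(\operatorname{tr}d\lambda-n\lambda(T)\bigr)dV.
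\end{equation}

Take $\lambda=i\omega$. By \eqref{e:helicity} with $f=1$, we have $i\omega(T)dV=c_n\Theta\wedge d\ol\Theta$. Therefore
\begin{equation}\label{e:dM}
d\M=R\,dV+nc_n(dz-\Theta)\wedge d\ol\Theta .
\end{equation}
Both $dz-\Theta$ and $d\ol\Theta$ have weight $n-\tau$, so the last term has weight $2n-2\tau<0$. Hence the limit \eqref{e:mass} exists.

Next take $\lambda=i\bar f\nabla f$, where $\alpha=f\ol\Theta$ is any $(0,n)$ form. This 1-form does not depend on the coframe, and $d\lambda=i\ol{\nabla f}\wedge\nabla f+i|f|^2d\omega$. So \eqref{e:div} becomes the Bochner formula
\begin{equation}\label{e:bochner}
d\bigl(ni\bar f\nabla f\wedge\theta\wedge d\theta^{n-1}\bigr)=\Bigl(\sum_j|f_{\bar j}|^2-\sum_j|f_j|^2+R|f|^2-ni\bar ff_0\Bigr)dV.
\end{equation}

We now choose $\alpha$. Let $\Xi=d\zeta_1\wedge\dots\wedge d\zeta_n$, so that $\Xi-dz$ has weight $n-\tau$. Let $\beta_1$ be the $(0,n-1)$ part of $\bar\zeta_1\,d\bar\zeta_2\wedge\dots\wedge d\bar\zeta_n$. Then $\db\beta_1$ is the $(0,n)$ part of $\ol\Xi$. Its coefficient differs from 1 by a function of weight $-\tau$, so $\Box_b'\beta_1\in\E^{-1-\tau}$. Theorem~\ref{t:middle} gives $u\in\E^{1-\tau}$ such that $\beta=\beta_1+u$ satisfies $\Box_b'\beta=0$. Put
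\[
\alpha=\db\beta=f\ol\Theta,\qquad\gamma=\alpha-\ol\Xi .
\]
Then $f_j=0$ for all $j$, and $f-1$ has weight $-\tau$.

The $\zeta_j$ are CR, so each $d\bar\zeta_j$ is a combination of $\theta$ and the $\theta^{\bar k}$. Hence $\gamma=\db u+\theta\wedge\xi$ with $\xi\in\E^{-1-\tau}$. Also $d\gamma=d\alpha$, so $d_H\gamma=0$ by \eqref{e:dalpha}. Thus \eqref{e:IP} gives
\begin{equation}\label{e:Igamma}
I(\gamma)=-\Pa(u).
\end{equation}

Consider the globally defined $2n$-form
\[
B=ni\bigl(\bar f\nabla f\wedge\theta\wedge d\theta^{n-1}+b_n\,\Xi\wedge\alpha\bigr).
\]
By \eqref{e:bochner}, \eqref{e:helicity} and $d\Xi=0$,
\begin{equation}\label{e:dB}
dB=\Bigl(\sum_j|f_{\bar j}|^2+R|f|^2\Bigr)dV-nc_n\,\bar\gamma\wedge d\gamma .
\end{equation}
To compare $B$ with $\M$ on the end, observe that $\bar f\nabla f-df-\omega$ has weight $-2\tau$, and that
\begin{align*}
\Xi\wedge\alpha={}&dz\wedge\ol\Theta+(f-1)\Theta\wedge\ol\Theta+(\Xi-dz)\wedge d\bar z\\
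&+(\Xi-dz)\wedge(\alpha-d\bar z)+(f-1)(dz-\Theta)\wedge\ol\Theta .
\end{align*}
The terms on the second line have weight $2n-2\tau$. Recall that $b_n\Theta\wedge\ol\Theta=d\theta^n$. Modulo forms of negative weight, we therefore have
\[
B-\M\equiv ni\,d\bigl((f-1)\theta\wedge d\theta^{n-1}\bigr)+nib_n(\Xi-dz)\wedge d\bar z .
\]
The right side is exact on the end. Hence $\re\int_{\{\rho=r\}}B\to m(\theta)$. Integrating \eqref{e:dB} and using \eqref{e:Igamma}, we obtain
\[
m(\theta)=\int_X\Bigl(\sum_j|f_{\bar j}|^2+R|f|^2\Bigr)dV+n\Pa(u).
\]
This is \eqref{e:identity}. Since $\tau-1>n-1$, Theorem~\ref{t:P} gives $\Pa(u)\geq0$. So $m(\theta)\geq0$.

\subsection{Vanishing of the torsion}

Suppose from now on that $m(\theta)=0$. Then $f_{\bar j}=0$, $R|f|^2=0$ and $I(\gamma)=0$. The function $|f|^2$ is constant along horizontal curves and tends to 1 at infinity, so $|f|=1$ by Chow's theorem. Hence $R=0$. The left side of \eqref{e:bochner} vanishes because $\nabla f\wedge\theta=0$, so $f_0=0$ as well. By \eqref{e:dalpha},
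\begin{equation}\label{e:dgamma}
d\gamma=\theta\wedge f\kappa .
\end{equation}
Differentiating this and taking the horizontal part gives $d\theta\wedge\kappa=0$.

Fix a point of $X$. By Lemma~\ref{l:cap}, a small neighbourhood $U$ of it lies in the boundary of a complex manifold $Y$. Choose a collar $U\times[0,1)\subset Y$, with second coordinate $y$. Extend $u$ to a $(0,n-1)$ form $\tilde u$ on the collar, and put $\tilde\gamma=\dbar\tilde u$. The pull-back of $\tilde\gamma$ to $U$ is $\db u+\theta\wedge\xi'$ for some $\xi'$. Adding $yv$ to $\tilde u$ changes it by the pull-back of $\dbar y\wedge v$, and $\dbar y$ pulls back to a nowhere vanishing multiple of $\theta$. So we can arrange that $\tilde\gamma$ pulls back to $\gamma$.

At a point of $U$, let $e^0,\dots,e^n$ be the $(1,0)$ covectors of $Y$ that restrict to $\theta,\theta^1,\dots,\theta^n$. Regard $\kappa$ as a form in $e^j$ and $\bar e^j$, $j\geq1$. The form $d\tilde\gamma=\partial\dbar\tilde u$ has type $(1,n)$ and restricts to \eqref{e:dgamma}. Comparing types, we find
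\[
d\tilde\gamma=f\,\bar e^0\wedge\kappa+e^0\wedge\bar e^0\wedge\kappa'
\]
for some $\kappa'$. The second term does not contribute to $\ol{d\tilde\gamma}\wedge d\tilde\gamma$. The first term is primitive for the metric $i\sum_{j=0}^ne^j\wedge\bar e^j$, because $d\theta\wedge\kappa=0$. By \eqref{e:HR}, the top degree form $c_n\ol{d\tilde\gamma}\wedge d\tilde\gamma$ is non-positive along $U$, and it is negative wherever $\kappa\neq0$.

Let $\phi\in C_0^\infty(U)$ with $\phi\geq0$, and let $s>0$ be small. Replace the CR structure on $U$ by the one induced by the embedding $x\mapsto(x,s\phi(x))$. This gives an asymptotically flat manifold $X_s$. We choose its contact form $\theta_s$ to depend smoothly on $s$, and to equal $\theta$ when $s=0$ and outside a fixed compact subset of $U$. On $U$, let $\gamma_s$ be the pull-back of $\tilde\gamma$, and let $u_s$ be the $(0,n-1)$ part of the pull-back of $\tilde u$. Elsewhere put $\gamma_s=\gamma$ and $u_s=u$. Then $\gamma_s=\db u_s+\theta_s\wedge\xi_s$ on $X_s$.

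The horizontal part of $d\gamma_s$ is smooth in $s$, is supported in a fixed compact set, and vanishes at $s=0$. So \eqref{e:IP} and Theorem~\ref{t:P}, applied on $X_s$, give
\[
I(\gamma_s)\leq\norm{d_H\gamma_s}^2\leq Cs^2.
\]
On the other hand, Stokes' theorem on the region $\{0\leq y\leq s\phi(x)\}$ gives
\[
I(\gamma_s)=I(\gamma)-c_n\int_{\{0\leq y\leq s\phi\}}\ol{d\tilde\gamma}\wedge d\tilde\gamma=s\int_U\phi\,g\,dV+O(s^2).
\]
Here $g\geq0$ is continuous, and $g>0$ wherever $\kappa\neq0$. Letting $s\to0$ shows that $\int\phi g\,dV=0$. As the point and $\phi$ were arbitrary, the torsion of $X$ vanishes identically.

\subsection{Flatness}

The Riemannian metric $\theta^2+\sum|\theta^j|^2$ is complete, because $\rho$ is proper and $d\rho$ is bounded. So the Reeb flow exists for all time. As the torsion vanishes, this flow preserves the pseudohermitian structure, and hence the metric and the curvature.

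On the end, $Tt=1+O(\rho^{-\tau})$. Thus an orbit that starts at a point with $t$ large tends to infinity. Any two orbits stay at a constant distance from each other, so every orbit tends to infinity. The curvature tends to zero there, so it vanishes identically.

The universal cover of $X$ therefore has a parallel admissible coframe, which satisfies $d\theta^j=0$. Write $\theta^j=dz_j'$. The form $\theta-\frac i2\sum(z_j'd\bar z_j'-\bar z_j'dz_j')$ is closed, so it equals $dt'$ for some function $t'$. The map $(z',t')$ to $\Hn$ is a local pseudohermitian isomorphism, and in particular a local isometry from a complete manifold. It is thus a covering map, and hence an isomorphism.

Finally, the end of $X$ is simply connected. So the universal cover has at least as many ends as $\pi_1(X)$ has elements. Since $\Hn$ has one end, $\pi_1(X)$ is trivial. This completes the proof of Theorem~\ref{t:pmt}. \qed

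\section{Appendix 1: The mass and the Green's function}

Suppose that the end carries the flat CR structure, and that
\[
\theta=e^\sigma\theta_0,\qquad\theta^j=e^{\sigma/2}\bigl(dz_j+i(Z^0_{\bar j}\sigma)\theta_0\bigr),
\]
where $\sigma-a\rho^{-2n}$ has weight $-2n-1$ for a constant $a$. This end has order $2n$. Terms of $\M$ that are at least quadratic in $\sigma$, or that involve $\sigma-a\rho^{-2n}$, have negative weight. So $m(\theta)=C_na$, where $C_n$ depends only on $n$.

To compute $C_n$, take $X=\Hn$ and $\sigma=a\sigma_1$, where $\sigma_1$ is smooth and equals $\rho^{-2n}$ near infinity. Let $\Delta_0=\sum(Z^0_jZ^0_{\bar j}+Z^0_{\bar j}Z^0_j)$. To first order in $a$, the scalar curvature is $-(n+1)\Delta_0\sigma$. Integrating \eqref{e:dM} over $\Hn$ and differentiating at $a=0$, we get
\[
C_n=-(n+1)\int_{\Hn}\Delta_0\sigma_1\;\theta_0\wedge d\theta_0^n.
\]
This is positive, because $-\Delta_0\rho^{-2n}$ is a positive multiple of the Dirac mass \cite{FS}.

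Differentiating the identity $\theta\wedge\Theta=e^{(n+2)\sigma/2}\theta_0\wedge dz$ gives
\[
\omega\equiv\frac{n+2}2\sum_j\bigl((Z^0_j\sigma)dz_j-(Z^0_{\bar j}\sigma)d\bar z_j\bigr)\pmod\theta .
\]
By \eqref{e:div} on $\Hn$, the first term of $\M$ therefore contributes $\frac{n+2}{2n+2}C_na$ to the limit. This is the relation with the $p$-mass stated in the introduction. Neither limit changes if the coframe is perturbed by terms of order greater than $2n$.

\begin{proof}[Proof of Corollary~\ref{c:yamabe}]
Jerison and Lee proved that the strict inequality implies the existence of a minimizer \cite{JL1}, and that it holds if $\hat X$ is not spherical \cite{JL2}. So we may assume that $\hat X$ is spherical and has positive CR Yamabe constant.

Choose $\hat\theta$ equal to the Heisenberg contact form in a chart centred at a point $p$, with norm $\hat\rho$. The conformal sublaplacian has a positive Green's function $G$ with pole $p$. After normalization, $G-\hat\rho^{-2n}$ is smooth near $p$, by hypoellipticity. Let $A$ be its value at $p$.

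The contact form $\theta=G^{2/n}\hat\theta$ on $X=\hat X\setminus\{p\}$ has $R=0$. The CR inversion $(z,w)\mapsto(z/w,-1/w)$ pulls $\theta_0$ back to $\rho^{-4}\theta_0$. It brings $\theta$ into the form above, with $a=2A/n$. By Theorem~\ref{t:pmt}, $A\geq0$.

If $A=0$, then $X$ is diffeomorphic to $\Hn$, so $\hat X$ is simply connected. Its developing map is then a covering of the sphere, hence a CR equivalence. This was excluded, so $A>0$. On a closed spherical manifold with $A>0$, the test function estimate of \cite[Section 5]{CC} (see also \cite{CCY}) shows that the CR Yamabe constant is smaller than that of the sphere.
\end{proof}

\section{Appendix 2: Sharpness of Theorem~\ref{t:main}}

\begin{prop}
On $\Hn$, the existence statement of Theorem~\ref{t:main} fails for $\mu=2n+1$ and for $\mu=-1$.
\end{prop}

\begin{proof}
For $\mu=2n+1$, take $\alpha=f\,d\bar z$ with $f=|w+i|^{-n-1}\in\E^{-Q}$. Suppose that $u\in\E^{1-Q}$ and that $\alpha-\dbar_0u=g\,d\bar z$ is coclosed. Then $Z_j^0g=0$ for all $j$. So $\int g\,dt$ is an antiholomorphic function of $z$ that tends to zero at infinity, and hence it vanishes. If $u_j$ are the coefficients of $u$, with suitable signs, it follows that
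\[
\int f\,dt=\sum_j\frac{\partial}{\partial\bar z_j}\int u_j\,dt,\qquad\int u_j\,dt=O(|z|^{1-2n}).
\]
By the divergence theorem, the integral of $f$ over $\{|z|<r\}\times\R$ is bounded as $r\to\infty$. But $f$ is positive and not integrable.

For $\mu=-1$, let $\ell=\log(w+i)$ and take $\alpha=(\ell-\bar\ell)\,d\bar z\in\E^0$. Suppose that $u\in\E^1$ and $\Box_0'u=\dbar_0^*\alpha$. Since $\bar\ell\,d\bar z$ is coclosed, the form
\[
v=\ell\,\bar z_1\,d\bar z_2\wedge\dots\wedge d\bar z_n-u\in\E^{3/2}
\]
satisfies $\Box_0'v=0$. Let $V$ be a right invariant vector field, acting on coefficients. It commutes with $\dbar_0$ and $\dbar_0^*$, and $Vv\in\E^{1/2}$. The uniqueness statement of Theorem~\ref{t:main} gives $V\dbar_0v=0$. So $\dbar_0v=\ell\,d\bar z-\dbar_0u$ has a constant coefficient. This is impossible, because $\dbar_0u$ is bounded and $\ell$ is not.
\end{proof}

The Rossi spheres are the non-standard left invariant strongly pseudoconvex CR structures on $S^3=SU(2)$. Every $L^2$ CR function on a Rossi sphere is even, and the quotient by $\pm1$ is embeddable; see \cite[Section 12.4]{CS}.

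\begin{prop}
On a blow-up $X$ of a Rossi sphere $\hat X$, there is no tempered function $\beta$ with $\Box_b\beta=0$ and $|\db\beta|\to1$ at infinity. So Corollary~\ref{c:beta}(b) and Theorem~\ref{t:main} fail on $X$.
\end{prop}

\begin{proof}
Let $\Omega_0\neq0$ be a left invariant 2-form annihilated by $T^{0,1}\hat X$. It is closed, since $d\Omega_0$ is an invariant 3-form with integral zero.

Suppose that $\beta$ exists, and write $\theta\wedge\ol{\db\beta}=g\,\Omega_0$. This form is closed by \eqref{e:dalpha}, so $g$ is a CR function on $X$. It is tempered, and $|g|\simeq G_p^3$ near $p$. Applying \cite[Theorem 4.4]{HY} to $\hat X/\{\pm1\}$, we get a smooth even CR function $\psi$ on $\hat X$ that vanishes exactly at $\pm p$. For large $k$, the product $\psi^kg$ is a CR function of class $C^1$ on $\hat X$, so it is even. Then $g$ is even. But $g$ is unbounded near $p$ and bounded near $-p$, a contradiction.
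\end{proof}

\end{document}
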